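\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{problem}[subsection]{Problem}
\newtheorem{rem}[subsection]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\scrB}{\mathcal{B}}
\newcommand{\scrO}{\mathcal{O}}
\newcommand{\scrR}{\mathcal{R}}
\newcommand{\scrS}{\mathcal{S}}

\title[Counting solutions of degenerate sparse systems]{Lattice indices and counting solutions of degenerate sparse systems of polynomials}
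\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the affine B\'ezout problem for square systems with a bounded number of monomials and \emph{arbitrary} complex coefficients. We prove that the number of isolated solutions on the torus is always an integer combination of boundedly many lattice indices which depend only on the exponents, with coefficients at most a fixed power of the logarithm of the degree. The same is true of the intersection multiplicity at the origin, and of the number of solutions on the affine space when it is finite. Consequently, as the coefficients of the system vary, each of these numbers takes only polylogarithmically many values; this fails in positive characteristic. The proof rests on an exact form of Bernstein's recursion which needs no non-degeneracy condition. In the plane it gives a deterministic polynomial time algorithm for the exact number of solutions of two coprime integer polynomials with a fixed number of terms.
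\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
The \emph{affine B\'ezout problem} asks for the exact number of isolated solutions of $n$ polynomial equations in $n$ unknowns. On the torus $(\cc^*)^n$ Bernstein's theorem \cite{bernstein} settles it for generic coefficients. The answer, a mixed volume, is a sum of determinants formed from the exponents, and the length of this sum is bounded in terms of the number of monomials. For special coefficients some solutions escape to infinity or are absorbed by components of positive dimension. Mondal \cite{mondal25} expressed the loss through \emph{ordered intersection multiplicities}, and proposed to compute these by repeated use of Newton diagrams, leaving open the complexity of the procedure. It is not clear a priori that the exact count retains any of the combinatorial structure of the generic one. We therefore consider the following question.

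\begin{problem}\label{problem}
Fix the number of monomials. Is there a description of the exact number of solutions which is valid for all coefficients, and whose shape does not depend on the degree?
\end{problem}

\subsection{}
We give two such descriptions in characteristic zero. The first (Theorem \ref{thm:main}) writes the number of solutions as a combination of the numbers of solutions of boundedly many \emph{binomial} systems, with integer coefficients which are polylogarithmic in the degree. The second (Theorem \ref{thm:recursion}) is an exact recursion on the dimension. It says that the contribution of a point at infinity is always one of finitely many linear forms evaluated at the exponents, however degenerate the system is there.

\subsection{}
Section \ref{sec:overview} contains examples and the precise statements. Part \ref{part:branches} proves the recursion by elementary algebra of power series. Part \ref{part:counting} combines it with a bound on unlikely intersections to prove the first description, and turns it into an algorithm in the plane. The main results that we quote are stated in Appendix \ref{app:quoted}.

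\subsection{The big picture in the context of earlier work}

\subsubsection{}
Bernstein's bound has been extended and refined by Philippon and Sombra \cite{ps} and by Mondal \cite{mondal21,mondal26}, among others. These results give estimates which are exact under a weaker non-degeneracy condition. Here we impose no such condition. For unrestricted systems, the number of solutions can be computed in the counting hierarchy by Andrews, Garg and Schost \cite{ags}. For a bounded number of monomials, Gabrielov \cite{gabrielov} bounded the multiplicity of an isolated solution \emph{on the torus} independently of the degree. No such bound holds at the origin or at infinity, which is where Bernstein's count loses its solutions.

\subsubsection{}
The closest earlier results concern one variable. Filaseta, Granville and Schinzel \cite{fgs}, Amoroso, Leroux and Sombra \cite{als}, and Amoroso, Sombra and Zannier \cite{asz} described common and multiple roots of lacunary polynomials uniformly in the exponents. The extension to several variables in \cite{als} is conditional on an effective form of Zilber's conjecture \cite{zilber}. Fuchs, Mantova and Zannier \cite{fmz} obtained uniformity of a related kind for factorization. All our theorems are unconditional.

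\subsubsection{}
We borrow two methods. The elimination in Section \ref{sec:elimination} follows the use of Noetherianity and Weierstrass division by Denef and van den Dries \cite{dd}. Section \ref{sec:unlikely} follows the point counting strategy of Pila and Zannier \cite{pz}, in the form given to it by Habegger and Pila \cite{hp}. That strategy normally needs a lower bound for Galois orbits. We need none, because the polylogarithmic upper bound of Binyamini, Novikov and Zak \cite{bnz} is already enough for our purpose.

\section{An overview of degenerate root counts and the main results}\label{sec:overview}

\subsection{Set up}\label{sec:setup}
Let $T:=(\cc^*)^n$, and consider Laurent polynomials
\[
f_i=\sum_{j=1}^N c_{ij}x^{a_j},\qquad i=1,\ldots,n,
\]
with arbitrary $c_{ij}\in\cc$. Let $A$ be the $N\times n$ matrix with rows $a_j$, and let $D\ge3$ bound the absolute values of its entries. We write $|\cdot|$ for the maximum norm of a vector, $\beta A:=\sum_j\beta_ja_j$ for $\beta\in\zz^N$, and $\xi^A:=(\xi^{a_1},\ldots,\xi^{a_N})$ for $\xi\in T$. By the \emph{affine set up} we mean that the $f_i$ are polynomials and $a_1,\ldots,a_n$ are the unit vectors. The latter can be arranged by adding monomials with zero coefficients.

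A \emph{$B$-lattice} of $A$ is a subgroup $\Lambda\subseteq\zz^n$ of finite index generated by vectors $\beta A$ with $|\beta|\le B$. The number of $B$-lattices is bounded in terms of $N$ and $B$. The index $[\zz^n:\Lambda]$ is the number of solutions of the corresponding binomial equations $x^{\beta A}=1$.

\begin{example}\label{ex:plane}
Let $k\ge2$, $0<a<b<ka$, $b\ne2a$, and
\[
f_1=y-1-x^a,\qquad f_2=y^k-1-cx^a-x^b .
\]
The mixed volume is $ka$. The solutions on $T$ correspond to the roots of $(1+x^a)^k-1-cx^a-x^b$ with $x\ne0$ and $x^a\ne-1$. The root $x=0$ has multiplicity $a$ if $c\ne k$, and $\min\{2a,b\}$ if $c=k$. With $g:=\gcd(a,b)$, there are $g$ roots with $x^a=-1$ if $(c-1)^{a/g}=(-1)^{b/g}$, and none otherwise. These roots are simple, since $b\neq 2a$. So the number of solutions on $T$ is one of
\[
ka-a,\qquad ka-\min\{2a,b\},\qquad ka-a-g,\qquad ka-\min\{2a,b\}-g .
\]
Each of $ka,a,2a,b,g$ is the index of a $2$-lattice. Note that the exponent $2a$ need not occur in the system, and that the condition $c=k$ mixes coefficients and exponents.
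\end{example}

Our main result is that this pattern is universal.

\begin{thm}\label{thm:main}
For all $n,N$ there is $B$ such that, for every system as in Section \ref{sec:setup}, each of the numbers listed below equals
\[
\sum_{\Lambda} n_\Lambda\,[\zz^n:\Lambda],\qquad n_\Lambda\in\zz,\quad |n_\Lambda|\le(\log D)^B,
\]
where the sum is over the $B$-lattices of $A$:
\begin{enumerate}
\item the number of isolated solutions on $T$, counted with or without multiplicities (components of positive dimension are allowed);
\item in the affine set up, the intersection multiplicity at the origin, if it is finite;
\item in the affine set up, the number of solutions on $\cc^n$ counted with multiplicities, if it is finite.
\end{enumerate}
\end{thm}

The lattices depend only on the exponents. The coefficients of the system enter only through the small integers $n_\Lambda$.

\begin{cor}\label{cor:few}
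Fix $n,N$. For given exponents, each number in Theorem \ref{thm:main} takes at most $(\log D)^{O(1)}$ values as the $c_{ij}$ range over $\cc$. A list containing all these values can be computed from $A$ in time polynomial in $\log D$. The same holds for the Milnor numbers of the isolated singularities at the origin of polynomials with $N$ given monomials. \qed
\end{cor}

The mixed volume can be of order $D^n$, and then almost no integer below it is the root count of a system with the given monomials. This is special to characteristic zero.

\begin{example}\label{ex:charp}
Let $q$ be a power of a fixed prime $p>3$. Over $\overline{\mathbb F}_p$ consider the system
\[
x^{q-1}=1,\qquad y^{q-1}=1,\qquad z=y^2-x^3-ax-b ,
\]
which has seven monomials. Let $a,b\in\mathbb F_q$ define an elliptic curve $E$. The solutions on the torus are simple, and their number differs from $(q-1)^2-|E(\mathbb F_q)|$ by at most $6$. Every integer prime to $p$ in $[-2\sqrt q,2\sqrt q]$ is the trace of Frobenius of such a curve \cite{waterhouse}. So the number of distinct root counts grows at least like $\sqrt q$.
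\end{example}

\subsection{}\label{sec:derived}
We now describe the recursion. A \emph{cone} is a nonempty subset of $\qq^N$ defined by finitely many homogeneous linear equations and strict inequalities. A \emph{curve} is a scheme which is empty or of pure dimension one. A \emph{branch} $\mathfrak b$ of a curve $C$ is a point of the nonsingular completion of one of its reduced components, and $m_{\mathfrak b}$ is the multiplicity of that component in $C$. If $C\subseteq T$ and $\mathfrak b$ is not centered in $T$, then $(\ord_{\mathfrak b}(x_1),\ldots,\ord_{\mathfrak b}(x_n))$ is a positive multiple of a unique primitive $u\in\zz^n$, the \emph{direction} of $\mathfrak b$. We write $T_u:=\{s^u:s\in\cc^*\}$.

Let $\scrS$ be a constructible subset, defined over $\qq$, of the space of triples $(c,A,\gamma)$ in $\cc^{nN}\times\cc^{Nn}\times(\cc^*)^N$. Its \emph{derived set} is
\[
\scrS(c,A):=\{\xi\in T:(c,A,\xi^A)\in\scrS\}.
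\]
It is defined by equations and inequations with a bounded number of monomials, whose coefficients are fixed polynomials in $c$ and $A$.

\begin{thm}\label{thm:recursion}
For all $n,N$ there is a finite list of triples $(\sigma_i,e_i,\scrS_i)$, where $\sigma_i\subseteq\qq^N$ is a cone, $e_i\in\zz^N$ and $\scrS_i$ is as above, with the following property. Assume that $a_1,\ldots,a_n$ are the unit vectors, and that $C:=V(f_1,\ldots,f_{n-1})\setminus V(f_n)\subseteq T$ is a curve. Let $I$ be the set of $i$ such that both $\{u\in\qq^n:Au\in\sigma_i\}$ and $\scrS_i(c,A)$ are nonempty. For $i\in I$, the first of these sets is a ray with primitive generator $u_i$, and the second is the union of a finite number $\nu_i$ of cosets of $T_{u_i}$. For each primitive $u\in\zz^n$,
\[
\sum_{\mathfrak b\text{ with direction }u}m_{\mathfrak b}\ord_{\mathfrak b}(f_n)=\sum_{i\in I,\ u_i=u}\langle e_iA,u\rangle\,\nu_i .
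\]
\end{thm}

Each $\nu_i$ counts the solutions of a sparse system in $n-1$ variables, on a subtorus complementary to $T_{u_i}$. Sums of orders along curves, as on the left hand side, are the local terms in the formula of \cite{mondal25} for ordered intersection multiplicities. We do not require the closure of $C$ to be a complete intersection, even set-theoretically.

\begin{cor}\label{cor:recursion}
In the affine set up, assume that $C$ is a curve, and that $V(f_1,\ldots,f_{n-1})\setminus V(f_n)\subseteq\cc^n$ has only finitely many points on the coordinate hyperplanes. Write $\delta_i:=\langle e_iA,u_i\rangle\nu_i$. Whenever the number in question is finite, and with multiplicities counted,
\begin{enumerate}
\item the number of solutions on $T$ is $-\sum_{i\in I}\delta_i$;
\item the intersection multiplicity at the origin is $\sum\delta_i$, over the $i\in I$ such that all coordinates of $u_i$ are positive;
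\item the number of solutions on $\cc^n$ is $-\sum\delta_i$, over the $i\in I$ such that some coordinate of $u_i$ is negative.
\end{enumerate}
Both assumptions hold after replacing $f_i$ by $f_i-\lambda_if_n$, $i<n$, with generic $\lambda_i\in\cc$.
\end{cor}

In the plane the $\nu_i$ count roots in one variable, and we can compute them.

\begin{thm}\label{thm:plane}
For each $N$ there is a deterministic algorithm with the following property. Its input is a pair of nonzero polynomials $f_1,f_2\in\zz[x_1,x_2]$ with at most $N$ terms, with coefficients and exponents written in binary. In polynomial time it decides whether they have a nonconstant common factor. If they do not, it computes the number of solutions on $\cc^2$ and on $(\cc^*)^2$, with multiplicities, and the intersection multiplicity at the origin.
\end{thm}

In particular, the Milnor number at the origin of an integer polynomial in two variables, with a fixed number of terms and finitely many critical points, is computable in polynomial time.

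\begin{rem}\label{rem:limits}
These results fall short of a complete solution of the affine B\'ezout problem in several ways. We do not estimate $B$ or the length of the list in Theorem \ref{thm:recursion}, and this list is built into the algorithm for each $N$. We have no polynomial time method for finding the $n_\Lambda$ when $n\ge3$, or in the presence of a common factor. Our statements on $\cc^n$, unlike the one on $T$, assume finiteness. Finally, the factor $(\log D)^B$ comes only from Proposition \ref{prop:unlikely}. The version with parameters of Zilber's conjecture \cite{zilber} would replace it by a constant.
\end{rem}

\part{Branches at infinity}\label{part:branches}

\section{Elimination with variable exponents}\label{sec:elimination}

\subsection{Set up}\label{sec:cells}
Write $\KK:=\cc((\epsilon))$ and $\scrR_k:=\cc[[\epsilon,z_1,\ldots,z_k]][1/\epsilon]$. Let $P=\Spec R_0$ be of finite type over $\qq$. A \emph{cell} is a product $Y\times\sigma$, where $Y=\Spec R$ is an integral locally closed subscheme of $P$, and $\sigma\subseteq\qq^N$ is a cone on which each coordinate has constant sign. Its \emph{points} are the pairs $(p,w)$ with $p\in Y(\cc)$ and $w\in\sigma\cap\zz^N$. An element $F$ of $R_0[[z_1,\ldots,z_k]][t_1^{\pm1},\ldots,t_N^{\pm1}]$ has a \emph{specialization} $F^{p,w}\in\scrR_k$, obtained by evaluating its coefficients at $p$ and setting $t_j=\epsilon^{w_j}$.

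\begin{thm}\label{thm:elimination}
Given such elements $F_1,\ldots,F_r,\phi$, let
\[
E^{p,w}:=\big(\scrR_k/\langle F_1^{p,w},\ldots,F_r^{p,w}\rangle\big)[1/\phi^{p,w}] .
\]
There is a partition of $P\times\qq^N$ into finitely many cells such that on each cell $\dim_\KK E^{p,w}$ is constant (possibly infinite). If it is finite on a cell, then there is $e\in\zz^N$ such that $\ord_\epsilon\det(\phi^{p,w}\mid E^{p,w})=\langle e,w\rangle$ at all points of that cell.
\end{thm}

\subsection{}
Fix a cell. Let $L:=\zz^N/(\sigma^\perp\cap\zz^N)$, and let $L_+$ be the monoid of the elements of $L$ which are nonnegative on $\sigma$. It is finitely generated, it generates $L$ because the closure of $\sigma$ contains no line, and its nonzero elements are strictly positive on $\sigma$. Let $\scrO_k$ be the ring of all formal sums $\sum_{\lambda\in L_+}g_\lambda t^\lambda$ with $g_\lambda\in R[[z_1,\ldots,z_k]]$, and let $\scrB_k$ be obtained from it by inverting all the $t^\lambda$. The ring $\scrO_k$ is a domain and a quotient of a power series ring over $R$. Hence it is Noetherian, and complete with respect to the ideal of series without constant term.

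For $w\in\sigma$ only finitely many $\lambda\in L_+$ satisfy a given upper bound on $\langle\lambda,w\rangle$. So each point of the cell defines a specialization $\scrB_k\to\scrR_k$, and each subcell defines a restriction homomorphism compatible with specializations.

We say that $g\in\scrB_k$ is \emph{prepared} if it is zero, or if after an invertible $\qq$-linear change of the $z_j$ it has the form $t^\lambda g_1$, where $g_1\in\scrO_k$ satisfies the following condition: setting $z_1,\ldots,z_{k-1}$ and all nonconstant $t$-monomials equal to zero turns $g_1$ into $z_k^d$ times a unit of $R[[z_k]]$, for some $d\ge0$. For $k=0$ the condition is that the constant term of $g_1$ is a unit of $R$. Prepared elements remain prepared on subcells. A nonzero prepared element has no zero specialization, and for $k=0$ it is a unit of $\scrB_0$.

\begin{lemma}\label{lemma:prepare}
Given finitely many elements of $\scrB_k$, the cell has a finite partition into subcells on each of which all of them are prepared.
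\end{lemma}

\begin{proof}
It suffices to treat one element $g\ne0$, and we may assume $g=\sum g_\lambda t^\lambda\in\scrO_k$. We use induction on $\dim Y+\dim\sigma$. Since $\qq[L_+]$ is Noetherian, there are distinct $\lambda_1,\ldots,\lambda_q$ with $g_{\lambda_i}\ne0$ such that every $\lambda$ with $g_\lambda\ne0$ lies in some $\lambda_i+L_+$. Subdivide $\sigma$ by the hyperplanes $\lambda_i=\lambda_j$. The induction hypothesis applies to the cones of smaller dimension. On each remaining cone $L$ is unchanged, and one $\lambda_i$ is strictly smaller than the others. There $g=t^{\lambda_i}g_1$, where $g_1$ is in the ring $\scrO_k$ of the new cell and has $t$-free part $g_{\lambda_i}$.

Let $d$ be the degree of the lowest homogeneous form of $g_{\lambda_i}$. After a $\qq$-linear change of the $z_j$, the coefficient $\rho\in R$ of $z_k^d$ is nonzero (for $k=0$ take $\rho=g_{\lambda_i}$). Then $g$ is prepared over $Y\setminus V(\rho)$. Finally, $V(\rho)$ is a finite disjoint union of integral affine locally closed subschemes of smaller dimension, to which the induction hypothesis applies.
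\end{proof}

\subsection{Proof of Theorem \ref{thm:elimination}}
Start with any partition into cells. On each cell we prove a more general statement by induction on $k$. Let $M$ be a finite $\scrB_k$-module with an endomorphism $\phi$, and put $E^{p,w}:=(M\otimes_{\scrB_k}\scrR_k)[\phi^{-1}]$. We claim that the conclusion of the theorem holds for these modules after subdividing the cell.

Let $M$ have $q$ generators and presentation matrix $U$, and lift $\phi$ to a $q\times q$ matrix $\Phi$. The block matrix $U':=(U\mid\Phi^q)$ presents $M/\phi^qM$. By Lemma \ref{lemma:prepare} we may assume that all minors of $U$ and $U'$ are prepared. The ranks of $U$ and $U'$ are then preserved by every specialization.

\subsubsection{}
Let $k=0$. The nonzero minors of $U$ are units, so $M$ is free. Subdivide until the coefficients of the characteristic polynomial of $\phi$ are prepared. Let its lowest nonzero coefficient occur in degree $i$. This coefficient is $t^e$ times a unit of $\scrO_0$, for some $e$. Then $\dim_\KK E^{p,w}=\operatorname{rank}(M)-i$, and the determinant of $\phi$ on $E^{p,w}$ has order $\langle e,w\rangle$.

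\subsubsection{}
Let $k\ge1$, and suppose that $U'$ has larger rank than $U$. At every point of the cell, $\phi^q$ is nonzero on $M\otimes\operatorname{Frac}(\scrR_k)$, a vector space of dimension at most $q$. So $\phi$ is not nilpotent on this space, and $E^{p,w}$ is not a torsion $\scrR_k$-module. Hence $\dim_\KK E^{p,w}=\infty$ on the whole cell.

\subsubsection{}
Let $k\ge1$, and suppose that the ranks are equal. Let $g$ be a nonzero minor of $U$ of maximal size ($g=1$ if $U=0$). By Cramer's rule $g\phi^qM=0$. So $g$ annihilates every $E^{p,w}$, and we may replace $M$ by $M/gM$. As $g$ is prepared, after a linear change of the $z_j$ Weierstrass division shows that $1,z_k,\ldots,z_k^{d-1}$ is a basis of $\scrB_k/\langle g\rangle$ over $\scrB_{k-1}$. It is also a basis of $\scrR_k/\langle g^{p,w}\rangle$ over $\scrR_{k-1}$. Thus $M$ is finite over $\scrB_{k-1}$, and $M\otimes_{\scrB_k}\scrR_k=M\otimes_{\scrB_{k-1}}\scrR_{k-1}$. The induction hypothesis completes the proof. \qed

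\section{Proof of the recursion}\label{sec:recursion}

\subsection{Set up}\label{sec:datum}
We work on $\TT:=(\cc^*)^N$ with coordinates $y$. Fix integers $r$ and $b$. A \emph{datum} consists of the following:
\begin{enumerate}
\item Laurent polynomials $F_1,\ldots,F_r,Q$ with exponents in $[-b,b]^N$;
\item an $N\times N$ integer matrix $\Xi$;
\item a function $h$, which is either a Laurent polynomial with exponents in $[-b,b]^N$, or of the form $y^\chi-1$ with $\chi\in\zz^N$ arbitrary. We treat the two kinds separately.
\end{enumerate}
Let $\Gamma\subseteq\TT$ be the subgroup on which the characters given by the rows of $\Xi$ are trivial, and let $\Gamma_\qq:=\{w\in\qq^N:\Xi w=0\}$. The datum is \emph{admissible} if the scheme
\[
C:=\big(V(F_1,\ldots,F_r)\cap\Gamma\big)\setminus V(Q)
\]
is a curve and $h$ vanishes identically on none of its components. Let $P$ be the space whose coordinates are the coefficients of the polynomials, the entries of $\Xi$ and $\chi$, and a point $\gamma\in\TT$. A constructible subset $\scrS$ of $P$ has a fiber $S\subseteq\TT$ over each datum.

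Let $\mathfrak b$ be a branch of $C$ not centered in $\TT$. Its vector of orders is $k_{\mathfrak b}w$, with $k_{\mathfrak b}\ge1$ and $w\in\Gamma_\qq$ primitive. There is $\gamma\in\Gamma$, unique modulo $T_w$, such that $y^\beta$ takes the value $\gamma^\beta$ at $\mathfrak b$ for all $\beta\in w^\perp$. We say that $\mathfrak b$ has \emph{type} $(w,\gamma)$. For a cone $\sigma$, we write $T_\sigma$ for the subtorus generated by the $T_w$ with $w\in\sigma\cap\zz^N$.

\begin{prop}\label{prop:boundary}
There is a finite list of quadruples $(\sigma_i,\mu_i,e_i,\scrS_i)$, where $\sigma_i$ is a cone not containing $0$, $\mu_i\in\zz_{>0}$, $e_i\in\zz^N$, and $\scrS_i\subseteq P$ is constructible over $\qq$, such that the following holds for every admissible datum.
\begin{enumerate}
\item Each fiber $S_i$ is invariant under $T_{\sigma_i}$.
\item Let $w\in\Gamma_\qq$ be primitive and $\gamma\in\Gamma$. There is a branch of type $(w,\gamma)$ if and only if $(w,\gamma)\in\sigma_i\times S_i$ for some $i$. This $i$ is unique, and summing over the branches of this type,
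\[
\sum m_{\mathfrak b}k_{\mathfrak b}=\mu_i,\qquad \sum m_{\mathfrak b}\ord_{\mathfrak b}(h)=\langle e_i,w\rangle .
\]
For $h=y^\chi-1$ the second identity is asserted only if $\langle\chi,w\rangle=0$ and $\gamma^\chi=1$.
\item If $\sigma_i\cap\Gamma_\qq$ and $S_i\cap\Gamma$ are nonempty, then the first is a ray, with primitive generator $w_i$, and the second is a finite union of cosets of $T_{w_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
For a point of $P(\cc)$ and $w\in\zz^N\setminus\{0\}$, let $j$ be the least index with $w_j\ne0$. Write $\tilde F:=F(\gamma\epsilon^w\exp(z))\in\scrR_N$ for a Laurent polynomial $F$, and define
\[
E:=\big(\scrR_N/\langle z_j,\ \Xi z,\ \tilde F_1,\ldots,\tilde F_r\rangle\big)[1/\tilde Q].
\]
For $h=y^\chi-1$ we put instead $\tilde h:=\langle\chi,z\rangle$. Let $\mu:=\dim_\KK E$. If $\mu$ is finite, let $\delta$ be $\ord_\epsilon\det(\tilde h\mid E)$ when $\tilde h$ is invertible on $E$, and $0$ otherwise.

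Apply Theorem \ref{thm:elimination} with $\phi=\tilde Q$ and with $\phi=\tilde Q\tilde h$, for each value of $j$. When $\mu$ is finite, $\tilde h$ is invertible on $E$ exactly when the two dimensions agree. We obtain finitely many cells on each of which $\mu$ is constant and, if $\mu$ is finite, $\delta$ is given by an integral linear form in $w$. Choose an arrangement of rational hyperplanes whose cones refine the cones of all these cells, and which contains the kernel of the difference of any two distinct forms obtained. On each cone $\sigma$ of this arrangement two of the forms agree either everywhere or nowhere.

For each such $\sigma\ne\{0\}$, each positive finite value $\mu_i$ of $\mu$, and each restriction $e_i|_\sigma$ of one of the forms, let $\scrS_i\subseteq P$ be the set where $(\mu,\delta)=(\mu_i,\langle e_i,w\rangle)$ for one, or equivalently every, integral $w\in\sigma$. Put $\sigma_i:=\sigma$. The set $\scrS_i$ is a union of bases of cells, hence constructible over $\qq$. The substitution $\epsilon\mapsto s\epsilon$ shows that $(\mu,\delta)$ is unchanged when $\gamma$ is replaced by $\gamma s^w$. This proves assertion (1).

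Now let $w\in\Gamma_\qq$ be primitive and $\gamma\in\Gamma$. The toric variety $X_w:=\Spec\cc[y^\beta:\langle\beta,w\rangle\ge0]$ is nonsingular, and its boundary divisor is $\TT/T_w$. The branches of type $(w,\gamma)$ are those centered at the point $\gamma T_w$ of this divisor. The linear forms in $w^\perp$ restrict to a system of coordinates on the hyperplane $z_j=0$, since $w_j\ne0$. So the substitution $y=\gamma\epsilon^w\exp(z)$ identifies the completed local ring of $X_w$ at $\gamma T_w$ with $\cc[[\epsilon,z]]/\langle z_j\rangle$. Under this identification the boundary is $\epsilon=0$, and the closure of $\Gamma$ is $\Xi z=0$.

It follows that $E$ is obtained by inverting $\epsilon$ and $\tilde Q$ in the completed local ring of the closure of $C$. It is therefore a product, over the branches $\mathfrak b$ of type $(w,\gamma)$, of Artinian local rings of length $m_{\mathfrak b}$. The residue field of each factor is the completed function field of $\mathfrak b$, which has degree $k_{\mathfrak b}$ over $\KK$. The norm of a function from this field to $\KK$ has order equal to the order of the function at $\mathfrak b$. Hence $\mu=\sum m_{\mathfrak b}k_{\mathfrak b}$ and $\delta=\sum m_{\mathfrak b}\ord_{\mathfrak b}(h)$. For $h=y^\chi-1$ we use here that $h=\exp(\tilde h)-1$ is $\tilde h$ times a unit when $\langle\chi,w\rangle=0$ and $\gamma^\chi=1$. This proves assertion (2).

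Only finitely many types occur, while a cone which avoids $0$ and is not a ray contains infinitely many primitive vectors. So assertion (3) follows from (1) and (2).
\end{proof}

We also need the corresponding statement inside the torus. Its first assertion recovers Gabrielov's bound \cite{gabrielov} in qualitative form.

\begin{prop}\label{prop:interior}
There are finitely many constructible sets $\scrS'_\ell,\scrS''_\ell\subseteq P$, empty by convention for all larger $\ell$, such that for all $\ell\ge1$ and $\gamma\in\Gamma$:
\begin{enumerate}
\item for any datum, $\gamma$ is an isolated point of length $\ell$ of the scheme $V(F_1,\ldots,F_r)\cap\Gamma$ if and only if $\gamma\in S'_\ell$;
\item for an admissible datum with $h=y^\chi-1$ and $\gamma^\chi=1$, the sum of $m_{\mathfrak b}\ord_{\mathfrak b}(h)$ over the branches of $C$ centered at $\gamma$ is $\ell$ if and only if $\gamma\in S''_\ell$.
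\end{enumerate}
\end{prop}

\begin{proof}
Let $J\subseteq\scrR_N$ be generated by $\Xi z$ and the $F_i(\gamma\exp(z))$. The length in assertion (1), finite or not, is $\dim_\KK\scrR_N/J$. The sum in assertion (2) is the dimension of
\[
\big(\scrR_N/(J+\langle\,\langle\chi,z\rangle-\epsilon\,\rangle)\big)[1/Q(\gamma\exp(z))],
\]
by the description of such algebras in the preceding proof. Now apply Theorem \ref{thm:elimination} with a single variable $t$ and $w=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:recursion} and Corollary \ref{cor:recursion}}\label{sec:proof-recursion}
Since $a_1,\ldots,a_n$ are the unit vectors, $\xi\mapsto\xi^A$ is an isomorphism of $T$ onto the subgroup $\Gamma$ defined by $y_j=y_1^{a_{j1}}\cdots y_n^{a_{jn}}$. The entries of the corresponding matrix $\Xi$ are affine linear in those of $A$. Put $L_i:=\sum_jc_{ij}y_j$. Theorem \ref{thm:recursion} is Proposition \ref{prop:boundary} with $F_i=L_i$ for $i<n$, $Q=h=L_n$, and $w=Au$.

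Near an isolated solution, $V(f_1,\ldots,f_{n-1})$ is a complete intersection curve on which $f_n$ is not a zero divisor. Under the assumptions of Corollary \ref{cor:recursion} each of its components through the solution meets $T$. So the multiplicity of the solution is the sum of $m_{\mathfrak b}\ord_{\mathfrak b}(f_n)$ over the branches of $C$ centered there. A branch with direction $u$ is centered at the origin if and only if all coordinates of $u$ are positive, and is centered in $\cc^n$ if and only if none is negative. The sum of $m_{\mathfrak b}\ord_{\mathfrak b}(f_n)$ over all branches is zero. This gives the three formulas.

After the replacement in the last sentence of the corollary, $V(f_1,\ldots,f_{n-1})\setminus V(f_n)$ is a generic fiber of the map $(f_1/f_n,\ldots,f_{n-1}/f_n)$ formed from the original system. It is therefore a curve in $T$, and is finite on each coordinate hyperplane. \qed

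\part{Counting: structure and computation}\label{part:counting}

\section{Unlikely intersections with one subgroup}\label{sec:unlikely}

\subsection{Set up}\label{sec:bounded}
A subset of $\TT$ has \emph{complexity} at most $b$ if it is a Boolean combination of at most $b$ sets $V(F)$, where the $F$ are Laurent polynomials with exponents in $[-b,b]^N$. In this section and the next, ``bounded'' and $O(1)$ refer to bounds depending only on $N$ and $b$. We use freely the standard uniform bounds for algebraic families. Translates, closures, irreducible components, singular loci, images under bounded homomorphisms, and loci of given fiber dimension of sets of bounded complexity have bounded complexity. The number of components is bounded, and so are the number and the degrees of generators of the ideal of a closed set. The fibers of the sets in Propositions \ref{prop:boundary} and \ref{prop:interior} have bounded complexity.

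For an algebraic subgroup $G\subseteq\TT$, not necessarily connected, let $G^\perp\subseteq\zz^N$ be the group of characters trivial on $G$. The \emph{size} $\|G\|$ is the least integer $\ge3$ such that $G^\perp$ is generated by vectors of norm at most $\|G\|$. Then $G^\perp$ has a basis of vectors of norm at most $N\|G\|$. If $H$ is a subtorus of bounded size, we identify $H$ and $\TT/H$ with standard tori by bounded matrices. By Cramer's rule, $G\cap H$ and the image of $G$ in $\TT/H$ then have size $\|G\|^{O(1)}$.

\begin{prop}\label{prop:unlikely}
Let $V\subseteq\TT$ be closed of complexity at most $b$, and let $G$ be an algebraic subgroup with $\dim V+\dim G<N$. Then $V\cap G$ is contained in a union of $(\log\|G\|)^{O(1)}$ cosets of proper subtori of bounded size.
\end{prop}

The proof occupies the rest of this section. We use induction on $N$, and we may assume $V\ne\emptyset$, so that $n:=\dim G<N$.

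\begin{lemma}\label{lemma:cit}
There is a set $\mathcal H$ of nontrivial subtori of bounded size with the following property. Let $W\subseteq V$ be closed and irreducible of positive dimension, let $x\in W$, and let $xH$ be the smallest coset of a subtorus containing $W$. Then there is $H'\in\mathcal H$ containing $H$ such that
\[
\dim H'-\dim_x(V\cap xH')\le\dim H-\dim W .
\]
\end{lemma}

\begin{proof}
We construct subtori $\TT=H_0\supsetneq H_1\supsetneq\cdots\supseteq H$ of bounded size. Given $H_i$, let $W_i$ be a component of $V\cap xH_i$ containing $W$. If $\dim H_i-\dim W_i\le\dim H-\dim W$, take $H'=H_i$. Otherwise $W$ lies in a component of $W_i\cap xH$ of dimension larger than $\dim W_i+\dim H-\dim H_i$. By Theorem \ref{thm:cit}, applied in $xH_i$, some bounded nontrivial character of $H_i$ is constant on $x^{-1}W$. It is trivial on $H$, by minimality of $H$. Let $H_{i+1}$ be the identity component of its kernel. The process stops after at most $N$ steps.
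\end{proof}

\subsection{}
For $H\in\mathcal H$ put $k_H:=\dim H-\dim(G\cap H)$, and let
\[
V_H:=\{x\in V:\dim_x(V\cap xH)\ge k_H\}.
\]
This is a closed set of bounded complexity. Suppose that it is nonempty, and let $\pi:\TT\to\TT/H$ be the projection. The nonempty fibers of $\pi|_{V_H}$ have dimension at least $k_H$ at every point. Hence
\[
\dim\overline{\pi(V_H)}+\dim\pi(G)\le\dim V-k_H+n-\dim(G\cap H)<N-\dim H .
\]
By the induction hypothesis $\pi(V_H\cap G)$, and therefore $V_H\cap G$, is covered by cosets as required. It remains to prove that $V^\circ:=V\setminus\bigcup_{H\in\mathcal H}V_H$ contains only $(\log\|G\|)^{O(1)}$ points of $G$, since points are cosets of the trivial subtorus.

\subsection{}
Choose a basis $\chi_1,\ldots,\chi_{N-n}$ of $G^\perp$ with $|\chi_i|\le N\|G\|$, and define $\psi:\cc^N\to\cc^{N-n}$ by $\psi_i(z):=\langle\chi_i,z\rangle/(2\pi\sqrt{-1})$. For $M>0$ let
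\[
Z:=\{z\in\cc^N:\ |\operatorname{Re}z_j|\le M,\ |\operatorname{Im}z_j|\le\pi\ \text{for all }j,\ \ \exp(z)\in V^\circ\},\qquad X:=\psi(Z)\cap\rr^{N-n}.
\]
If $z\in Z$ and $\exp(z)\in G$, then $\psi(z)$ is an integer point of $X$ of norm at most $N^2\|G\|$.

We claim that $\psi|_Z$ has finite fibers and that $X$ contains no semialgebraic arc. Otherwise $Z$ has an infinite bounded subanalytic subset which $\psi$ maps into a real algebraic curve. This subset contains a nonconstant real analytic arc $z(\tau)$, which we extend holomorphically near $\tau=0$. Let $W\subseteq V$ be the Zariski closure of $\exp(z(\tau))$, let $x:=\exp(z(0))\in V^\circ$, and let $xH$ be the smallest coset of a subtorus containing $W$. The germ $z(\tau)-z(0)$ lies in the Lie algebra of $H$, and on this Lie algebra the kernel of $\psi$ has dimension $\dim(G\cap H)$. So $\trdeg_\cc\cc(z(\tau))\le1+\dim(G\cap H)$. Theorem \ref{thm:ax} gives
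\[
\dim W+1+\dim(G\cap H)\ge\dim H+1 .
\]
With $H'$ as in Lemma \ref{lemma:cit} we obtain
\[
\dim H'-\dim_x(V\cap xH')\le\dim(G\cap H)\le\dim(G\cap H').
\]
This says that $x\in V_{H'}$, a contradiction. The claim follows.

The set $X$ and the fibers of $\psi|_Z$ are defined by finitely many formulas of the kind allowed in Theorem \ref{thm:bnz}, with the coefficients defining $V^\circ$ and the entries of the $\chi_i$ as parameters. Hence the fibers have bounded cardinality, and $X$ has $(\log\|G\|)^{O(1)}$ integer points of norm at most $N^2\|G\|$. Neither bound depends on $M$. Letting $M\to\infty$ completes the proof of Proposition \ref{prop:unlikely}. \qed

\section{Proof of the formula in terms of lattice indices}\label{sec:indices}

We call an integer a \emph{small combination for $G$} if it has the form
\[
\sum_H n_H\,|G\cap H|,\qquad n_H\in\zz,\quad|n_H|\le(\log\|G\|)^{O(1)},
\]
where $H$ ranges over the algebraic subgroups of bounded size with $G\cap H$ finite. A sum of $(\log\|G\|)^{O(1)}$ small combinations is again one. If $H$ has bounded size, then a small combination for $G\cap H$ is a small combination for $G$. Theorem \ref{thm:main} will follow from the next result, which also covers overdetermined systems and inequations.

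\begin{thm}\label{thm:count}
Let $S\subseteq\TT$ have complexity at most $b$, and let $G$ be an algebraic subgroup such that $S\cap G$ is finite. Then $|S\cap G|$ is a small combination for $G$.
\end{thm}

We use induction on $N$, the case $N=0$ being trivial. Write $n:=\dim G$. We first treat two special cases.

\subsection{Invariant sets}\label{sec:invariant}
Suppose that $S$ is invariant under a nontrivial subtorus $H$ of bounded size, and that $S\cap G\ne\emptyset$. Then $G\cap H$ is finite. With $\pi:\TT\to\TT/H$, the induction hypothesis gives
\[
|S\cap G|=|G\cap H|\,|\pi(S)\cap\pi(G)|=\sum_{H'}n_{H'}\,|G\cap H|\,|\pi(G)\cap H'|=\sum_{H'}n_{H'}\,|G\cap\pi^{-1}(H')| ,
\]
which is a small combination for $G$.

\subsection{Sets of small dimension}\label{sec:small}
Suppose that $\dim S+n<N$. Apply Proposition \ref{prop:unlikely} to the closure of $S$, and group the cosets by their subtori. This covers $S\cap G$ by boundedly many sets, each a disjoint union of $(\log\|G\|)^{O(1)}$ cosets of one proper subtorus of bounded size. Every intersection of these sets has the same form. By inclusion and exclusion, $|S\cap G|$ is a signed sum of $(\log\|G\|)^{O(1)}$ numbers $|S\cap G\cap xH|$, with $H$ a proper subtorus of bounded size. If such a number is nonzero, we may take $x\in G$. It then equals $|(x^{-1}S\cap H)\cap(G\cap H)|$, and the induction hypothesis applies in $H$.

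\subsection{The general case}
We may assume that $S$ is locally closed and irreducible, that $S\cap G\ne\emptyset$, and, by Section \ref{sec:small}, that $\dim S\ge N-n$. If $n=N$, then $S$ is a point and there is nothing to prove. Otherwise choose a basis $\chi_1,\ldots,\chi_{N-n}$ of $G^\perp$, and consider the map
\[
(y^{\chi_1},\ldots,y^{\chi_{N-n}}):S\to(\cc^*)^{N-n}.
\]
Its fiber $S\cap G$ is finite and nonempty. So $\dim S=N-n$ and the map is dominant, hence generically \'etale.

The locus where $S$ is nonsingular and the map is \'etale has bounded complexity, because the $\chi_i$ enter the Jacobian only as coefficients. Choose generators $F_1,\ldots,F_r$ of the ideal of $\bar S$, and a Laurent polynomial $Q$ such that $S^*:=\bar S\setminus V(Q)$ is nonempty and contained in this locus. We can take $r$ and all the degrees bounded. Section \ref{sec:small} applies to $S\setminus S^*$, so it suffices to count $S^*\cap G$.

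Let $\Gamma$ be the subgroup defined by $\chi_2,\ldots,\chi_{N-n}$, and put $\chi:=\chi_1$ and $h:=y^\chi-1$. Then $C:=S^*\cap\Gamma$ is a nonsingular curve on which $y^\chi$ is \'etale. So we have an admissible datum, and $G=\Gamma\cap\ker\chi$. The sum of $\ord_{\mathfrak b}(h)$ over all branches of $C$ is zero. We split it into three parts.

\subsubsection{}
The branches centered in $C$ contribute $|S^*\cap G|$.

\subsubsection{}
By Proposition \ref{prop:interior}, the branches centered in $\TT\setminus C$ contribute
\[
\sum_\ell\ell\,\big|S''_\ell\cap\bar S\cap V(Q)\cap G\big| .
\]
The sum has boundedly many terms, and $\dim(\bar S\cap V(Q))<N-n$. So this is a small combination, by Section \ref{sec:small}.

\subsubsection{}
For the remaining branches we use Proposition \ref{prop:boundary}. Fix $i$ as in its assertion (3), and consider the branches with types in $\sigma_i\times S_i$. Note that for any $\beta\in\zz^N$ with $\langle\beta,w_i\rangle\ne0$, each coset of $T_{w_i}$ contains exactly $|\langle\beta,w_i\rangle|$ points of $\ker\beta$.

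If $\langle\chi,w_i\rangle>0$, then $h$ has order zero on these branches. If $\langle\chi,w_i\rangle<0$, then $\ord_{\mathfrak b}(h)=k_{\mathfrak b}\langle\chi,w_i\rangle$, and they contribute
\[
\mu_i\langle\chi,w_i\rangle\,\big|(S_i\cap\Gamma)/T_{w_i}\big|=-\mu_i\,|S_i\cap G| .
\]
If $\langle\chi,w_i\rangle=0$, then only the types with $\gamma\in G$ contribute, and they give $\langle e_i,w_i\rangle\,|(S_i\cap G)/T_{w_i}|$. This is zero if $\langle e_i,w_i\rangle=0$, and otherwise equals
\[
\sgn\langle e_i,w_i\rangle\;\big|S_i\cap(G\cap\ker e_i)\big| .
\]
The set $S_i$ is invariant under the nontrivial subtorus $T_{\sigma_i}$, which has bounded size. So Section \ref{sec:invariant}, applied to $G$ or to $G\cap\ker e_i$, shows that each contribution is a small combination for $G$. There are boundedly many $i$, and Theorem \ref{thm:count} follows. \qed

\subsection{Proof of Theorem \ref{thm:main}}
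If $A$ has rank less than $n$, then no solution on $T$ is isolated. Otherwise $\varphi:\xi\mapsto\xi^A$ is a finite \'etale map onto a subtorus $G$ with $\|G\|\le D^{O(1)}$. For any subgroup $H$ with $G\cap H$ finite,
\begin{equation}\label{eq:index}
|\ker\varphi|\,|G\cap H|=|\varphi^{-1}(H)|=[\zz^n:\{\beta A:\beta\in H^\perp\}],
\end{equation}
and the lattice on the right is a $\|H\|$-lattice of $A$.

Apply assertion (1) of Proposition \ref{prop:interior} to $\Gamma=G$ and the linear forms $L_i=\sum_jc_{ij}y_j$. The number of isolated solutions on $T$ is $|\ker\varphi|\sum_\ell\ell\,|S'_\ell\cap G|$ with multiplicities, and $|\ker\varphi|\sum_\ell|S'_\ell\cap G|$ without. Assertion (1) of Theorem \ref{thm:main} follows from Theorem \ref{thm:count} and \eqref{eq:index}.

In the affine set up $\varphi$ is injective. Replacing $f_i$ by $f_i-\lambda_if_n$ changes neither $A$ nor the ideal, so we may use Corollary \ref{cor:recursion}. Each nonzero term $\delta_i$ equals $\pm|S_i\cap\ker e_i\cap G|$. Assertions (2) and (3) follow from Theorem \ref{thm:count} and \eqref{eq:index} as well. \qed

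\section{Computation in the plane}\label{sec:plane}

The algorithm needs the following count in one variable. Its proof adapts the reductions of \cite{fgs,als,asz}, so as to include roots of unity and coefficients of unbounded height.

\begin{lemma}\label{lemma:univariate}
Fix $N$ and $b$. Let $V\subseteq\TT$ be defined by at most $b$ integer Laurent polynomials with exponents in $[-b,b]^N$. Let $a\in\zz^N$ be such that $Z(V):=\{s\in\cc^*:s^a\in V\}$ is finite. Then $|Z(V)|$ can be computed in time polynomial in the bit size of $a$ and of the coefficients.
\end{lemma}

\begin{proof}
We first compute the number $\tau(V)$ of roots of unity in $Z(V)$. Substitute $s^a$ into the equations, collect terms, and discard the equations which become zero. A vanishing sum splits into minimal vanishing subsums. So by Theorem \ref{thm:mann}, the roots of unity in $Z(V)$ form a union of boundedly many solution sets of systems $s^{d_j}=\omega_j$. Here the $d_j$ are nonzero differences of exponents and the $\omega_j$ are roots of unity of bounded order, and the relevant systems can be listed by testing boundedly many sums. Such a system has either no solution or $\gcd_j(d_j)$ solutions, and Euclid's algorithm decides which. Inclusion and exclusion gives $\tau(V)$.

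We compute $|Z(V)|$ by lexicographic induction on $(N,\dim V)$. For fixed dimension and degree, components over $\qq$ can be found in polynomial time \cite{chistov}. By inclusion and exclusion we may therefore assume that $V$ is irreducible over $\qq$. If $a=0$, then $Z(V)$ is empty. Otherwise dividing $a$ by the gcd of its entries divides $|Z(V)|$ by the same number, so we may assume that $a$ is primitive. Let $\eta$ bound the logarithmic heights of the equations, and let $\kappa$ be a constant larger than that of Theorem \ref{thm:asz} and than all differences of exponents of the equations. Take the first of the following cases which applies.

(i) If $|a|\le(\kappa(1+\eta))^{2N}$, then the equations in $s$ have degree polynomial in the input size. We compute the squarefree part of their gcd. This covers $N=1$.

(ii) If $\langle\beta,a\rangle=0$ for a primitive $\beta$ with $|\beta|\le\kappa$, we replace $\TT$ by $\ker\beta$. This lowers $N$.

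(iii) Suppose that $V=V(F)$ is a hypersurface, with $F$ irreducible over $\qq$, and assume $\kappa$ was also chosen larger than the differences of exponents of $F$. Put $\theta:=\sum a_jy_j\,\partial/\partial y_j$. Since (ii) does not apply, the $q$ monomials of $F$ have distinct $a$-degrees. So $F$ does not divide $\theta F$, and $V_k:=V(F,\theta F,\ldots,\theta^kF)$ has smaller dimension than $V$ for $k\ge1$. A nonzero root of $F(s^a)$ has multiplicity less than $q$, and its multiplicity exceeds $k$ exactly when it lies in $Z(V_k)$. Hence $|Z(V)|+\sum_{k=1}^{q}|Z(V_k)|$ is the difference between the largest and the smallest exponent of $F(s^a)$. This determines $|Z(V)|$ by induction.

(iv) Otherwise $V$ has codimension at least two. For a subtorus $H$ let $V^H:=\{x:xH\subseteq V\}$. This set is defined over $\qq$ by the $H$-homogeneous parts of the equations of $V$. Consequently, the union $V'$ of the cosets of positive dimension contained in $V$ is the union of the $V^H$ over a fixed finite list of nontrivial subtori, namely those cut out, up to finite index, by differences of exponents of the equations. If $V^H=V$ for some $H$ in the list, we pass to $\TT/H$, which lowers $N$. If not, then $\dim V'<\dim V$. By Theorem \ref{thm:asz} every element of $Z(V)\setminus Z(V')$ is a root of unity, so that $|Z(V)|=|Z(V')|+\tau(V)-\tau(V')$.

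The recursion has bounded depth and bounded branching. Each step keeps the number and the degrees of the equations bounded, and increases the bit size polynomially.
\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}}
Put the system in the affine set up, and take the list of Theorem \ref{thm:recursion} for $n=2$. For each $i$ we decide by linear algebra whether $\{u:Au\in\sigma_i\}$ is a ray, and discard $i$ if it is not. If it is, we compute its primitive generator $u_i$ and complete it to a basis $u_i,v_i$ of $\zz^2$. Then $\nu_i$ is the number of $s\in\cc^*$ with $s^{v_i}\in\scrS_i(c,A)$.

The fiber of $\scrS_i$ is a disjoint union of boundedly many differences $V\setminus V'$, where $V'\subseteq V$ are closed sets defined by integer polynomials of bounded degree and polynomial bit size. Take $a:=Av_i$. Each $Z(V)\setminus Z(V')$ is finite. So either $Z(V)=Z(V')=\cc^*$, which we detect by collecting terms, or both sets are finite and Lemma \ref{lemma:univariate} applies. Thus $\nu_i$, and with it $\delta_i$, is computable in polynomial time.

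In the same way we compute $\sum_i\mu_i\nu_i$ for the lists of Proposition \ref{prop:boundary} with $F_1=L_1$ and $h=1$, once for $Q=1$ and once for $Q=L_2$. Every component of a curve in $T$ has a branch which is not centered in $T$. So the two sums agree if and only if $f_1$ and $f_2$ have no common component in $T$. A common factor $x_1$ or $x_2$ is found by inspection.

Finally, suppose that there is no common factor, and write $f_1=x_1^{k_1}x_2^{k_2}g$ with $g$ divisible by neither variable. Intersection multiplicities are additive in $f_1$. The contributions of the axes are given by the degrees and the orders of $f_2(0,x_2)$ and $f_2(x_1,0)$. The system $g,f_2$ satisfies the assumptions of Corollary \ref{cor:recursion}, which gives the remaining contributions. \qed

\part{Appendix}
\appendix

\section{Results from the literature used in the article}\label{app:quoted}

\begin{thm}[Ax \cite{ax}]\label{thm:ax}
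Let $z:(\cc,0)\to\cc^N$ be a nonconstant holomorphic germ, and let $H$ be the smallest subtorus of $\TT$ such that $\exp(z)$ lies in a coset of $H$. Then $\trdeg_\cc\cc(z,\exp(z))\ge\dim H+1$.
\end{thm}

\begin{thm}[Zilber \cite{zilber}, Bombieri--Masser--Zannier \cite{bmz}; see {\cite[Theorem 4.6]{kirby}}]\label{thm:cit}
For all $N,b$ there is $\kappa$ with the following property. Let $V\subseteq\TT$ be closed and irreducible of complexity at most $b$, and let $W$ be a component of $V\cap xH$ for a coset $xH$ of a subtorus. If $\dim W>\dim V+\dim H-N$, then some $y^\beta$ with $0<|\beta|\le\kappa$ is constant on $W$.
\end{thm}

\begin{thm}[Binyamini--Novikov--Zak {\cite[Theorem 1]{bnz}}]\label{thm:bnz}
Fix a first order formula in the language of ordered fields with additional symbols for $\exp|_{[-M,M]}$, $\sin|_{[-\pi,\pi]}$ and $\cos|_{[-\pi,\pi]}$. There is $\kappa$ such that, for every $M$ and all values of the real parameters in the formula, the set $X\subseteq\rr^k$ it defines has at most $\kappa$ connected components. If $X$ contains no semialgebraic arc, then for each $R\ge3$ it has at most $(\log R)^\kappa$ integer points of norm at most $R$.
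\end{thm}

This is the case of restricted sub-Pfaffian sets in \cite{bnz}, where the bounds depend only on the format and the degree of the set. These are independent of the parameters and of $M$, as in the proof of \cite[Corollary 1]{bnz}.

\begin{thm}[Mann \cite{mann}]\label{thm:mann}
Let $\sum_{j=1}^qc_j\zeta_j=0$, where the $c_j$ are nonzero rational numbers and the $\zeta_j$ are roots of unity, and assume that no proper nonempty subsum vanishes. Then the order of each $\zeta_j/\zeta_k$ divides the product of the primes up to $q$.
\end{thm}

\begin{thm}[Amoroso--Sombra--Zannier {\cite[Theorem 2.3, Remark 2.4]{asz}}]\label{thm:asz}
For all $N,b$ there is $\kappa$ with the following property. Let $V\subseteq\TT$ have codimension at least two, and be defined over $\qq$ by polynomials of degree at most $b$ and logarithmic height at most $\eta$. Let $a\in\zz^N$ be primitive, and let $s\in\cc^*$ not be a root of unity. Assume that $s^a\in V$, and that $s^a$ lies in no coset of positive dimension contained in $V$. Then either $|a|\le(\kappa(1+\eta))^{2N}$, or $\langle\beta,a\rangle=0$ for some $\beta\in\zz^N$ with $0<|\beta|\le\kappa$.
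\end{thm}

\end{document}
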